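\documentclass[aps,pra,10pt]{revtex4-2}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,braket,booktabs}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\pe}{\mathrel{+}=}
\newcommand{\me}{\mathrel{-}=}
\newcommand{\xe}{\mathrel{\oplus}=}
\newcommand{\cV}{\mathsf{V}}
\newcommand{\cP}{\mathsf{P}}
\newcommand{\cI}{\mathsf{I}}

\begin{document}

\title{Quantum Integer Multiplication in Optimal Depth without Ancillas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct an exact quantum circuit that adds the product of two $n$-bit integers to a $2n$-bit register in depth $O(\log n)$, using only the $4n$ qubits of these three registers. The number of qubits is minimal, and the depth is optimal up to a constant factor. The circuit has $O(n(\log n)^{1-\kappa})$ gates for an absolute constant $\kappa>0$. Earlier multipliers of logarithmic depth use superlinearly many ancillas, and earlier ancilla-free multipliers have polynomial depth. The main step splits a number-theoretic Fourier transform into a part of depth $o(\log n)$ and a correction that involves a vanishing fraction of the data. The correction is evaluated by QFT-based multi-input adders on qubits borrowed from the inputs. With $o(n)$ clean ancillas, NOT, CNOT and Toffoli gates achieve the same depth and size.

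\begin{description}
\item[Keywords] Quantum multiplication, Circuit depth, Ancilla-free circuits, QFT adder
\end{description}
\end{abstract}

\maketitle

\section{Introduction}

A quantum computer has a limited number of qubits and can keep them coherent for a limited time. The width and the depth of a circuit are therefore its two basic costs. They usually compete, since operations that run in parallel need room for their intermediate results, and a reversible circuit cannot discard these results.

For addition this conflict has been resolved. The early ripple-carry adder \cite{vedral} and the adder based on the quantum Fourier transform (QFT) \cite{draper} have linear depth. Remaud and Vandaele reached depth $O(\log^2n)$ without ancillas \cite{remaud}, and Nie, Tang, Sun and Zi reached the optimal $O(\log n)$ \cite{adder}. Logarithmic depth is also known for adding a constant with one borrowed qubit \cite{luo} and for computing the Hamming weight with no ancillas \cite{hamming}.

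For multiplication the conflict has remained, as Table~\ref{tab} shows. Kurt, \c{C}akmak and Gen\c{c}ten store the partial products and sum them with a multi-input QFT adder, on $2n^2+n+1$ qubits \cite{kurt}. Carry-save multipliers attain depth $O(\log n)$ with quadratically many ancillas \cite{gossett,sun}. The Sch\"onhage--Strassen algorithm needs less workspace, but still a superlinear amount \cite{nie}. Kahanamoku-Meyer and Yao removed all ancillas with $O(n^{1+\epsilon})$ gates, but their circuits of sublinear depth need ancillas again \cite{kmy}. Halpenny, Sireesh and Wallden extended that method to in-place multiplication \cite{halpenny}. On the classical side, the $O(n\log n)$ bound of Ref.~\cite{hvdh} was recently broken \cite{oaimult}, as was the same bound for the discrete Fourier transform \cite{oaidft}.

\begin{table}[ht]
\caption{Circuits for the product of two $n$-bit quantum integers. The gate count in the first row is read off from the circuit.}
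\label{tab}
\begin{tabular}{lccc}
\toprule
 & Ancillas & Depth & Gates\\
\midrule
Multi-input QFT adder \cite{kurt} & $O(n^2)$ & polynomial & $O(n^3)$\\
Carry-save \cite{gossett,sun} & $O(n^2)$ & $O(\log n)$ & $O(n^2)$\\
Sch\"onhage--Strassen \cite{nie} & $O(n\log n\log\log n)$ & $O(\log^2n)$ & $O(n\log n\log\log n)$\\
Toom--Cook in the phase \cite{kmy} & $0$ & polynomial & $O(n^{1+\epsilon})$\\
This work & $0$ & $O(\log n)$ & $O(n(\log n)^{1-\kappa})$\\
\bottomrule
\end{tabular}
\end{table}

Here we show that the smallest width and the smallest order of depth can be attained together. We adapt the network of Refs.~\cite{oaimult,oaidft}, which saves operations but has long sequential paths. Our main contribution is to turn that saving into a saving of depth on almost all of the data, and to correct the remainder exactly in a small space. The split recalls the use of concentration in the non-rigidity of Hadamard matrices \cite{alman}. Depth--size tradeoffs for irreversible linear circuits of unbounded fan-in are studied in Ref.~\cite{wht}.

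\section{Theory}

This section develops arithmetic on workspace whose contents are unknown. We first give rules for composing such circuits. We then construct two adders and reduce integer multiplication to convolution.

\subsection{Gates and Borrowed Qubits}

Circuits are unitary, any qubits may interact, and gates on disjoint qubits run simultaneously. We call NOT, CNOT and Toffoli \emph{classical} gates. The other gates are those of the QFT: the Hadamard gate and the phase gates $P(\pm2\pi/2^k)$ with at most one control. Logarithms have base two.

The prefix parities of $k$ bits can be formed in place with $O(k)$ CNOT gates in depth $O(\log k)$ \cite{remaud}. The same bounds follow for the fan-out of one bit onto $k$ arbitrary targets. We also use the following adder.

\begin{fact}[Ref.~\cite{adder}, Theorem 1]\label{f:add}
The map $\ket{a,b}\mapsto\ket{a,a+b\bmod 2^k}$ has an ancilla-free circuit of $O(k)$ classical gates and depth $O(\log k)$.
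\end{fact}

A circuit \emph{borrows} a qubit if it uses the qubit but acts on it as the identity overall. A subroutine may thus borrow any qubit outside its input and target, including workspace of the routine that calls it.

A register holds an element of a product of groups $\Z/2^k$, so every bit pattern is a valid value. A circuit \emph{accumulates} $f$ if it maps $\ket{x,t}$ to $\ket{x,t+f(x)}$, possibly with borrowed qubits. If the addition is bitwise XOR, we say that it \emph{toggles} $f$. A \emph{call} is one use of a circuit or of its inverse. The following identities are standard \cite{barenco,benor,buhrman}. Ref.~\cite{catalytic} uses borrowed memory for fast sequential multiplication.

\begin{lemma}\label{l:rules}
Suppose that $f$ and $g$ can be accumulated. Each of the following takes $O(1)$ calls and $O(1)$ borrowed copies of the registers involved.
\begin{enumerate}
\item[(a)] If an additive map $T$ can be accumulated on a stored argument, then $T(f)$ can be accumulated. Here $T$ may depend on other stored bits. The conclusion also holds if some circuit performs an additive bijection that leaves $T(x)$ in designated registers whenever the registers other than $x$ start at zero.
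\item[(b)] If a biadditive map $\beta$ can be accumulated on stored arguments, then $\beta(f,g)$ can be accumulated.
\item[(c)] Let $\sigma_j$ be involutions on disjoint sets of $O(1)$ bits. If a string $q$ can be toggled and no $\sigma_j$ changes its value, then all $\sigma_j^{q_j}$ can be applied.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $d$ and $e$ be borrowed. For (a), perform $t\me T(d)$, $d\pe f$, $t\pe T(d)$, $d\me f$. In the second case, the designated outputs are an additive function of all the registers. This function is accumulated by running the circuit, adding the outputs to $t$ and reversing the circuit. Apply the first case to $f$ padded with zeros. For (b), use
\begin{equation}
\beta(f,g)=\beta(d+f,e+g)-\beta(d+f,e)-\beta(d,e+g)+\beta(d,e).
\end{equation}
For (c), apply each $\sigma_j^{d_j}$, toggle $d\xe q$, and repeat both steps.
\end{proof}

In particular, every Boolean function of $O(1)$ togglable bits is togglable. Every permutation of $O(1)$ bits can be conditioned on togglable bits that do not depend on them, since it is a product of transpositions. Parallel instances of these constructions share their calls.

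\subsection{Addition of a Number That Is Not Stored}

Without clean qubits there is nowhere to store an addend. The next lemma needs only the ability to toggle it. A constant addend, treated in Ref.~\cite{luo}, is a special case.

\begin{lemma}\label{l:virtual}
If the bits of an integer $f$ can be toggled, then $f$ can be accumulated modulo $2^k$. This takes $O(1)$ calls, $O(k)$ further classical gates and borrowed qubits, and further depth $O(\log k)$.
\end{lemma}

\begin{proof}
It suffices to find a circuit $U$ that adds $f$ to a borrowed word $z$ of even length and may disturb other borrowed bits. The sequence $t\me z$, $U$, $t\pe z$, $U^{-1}$ then accumulates $f$. Each base-4 digit of $f$ is its low bit plus twice its high bit, and $\sum e_j4^j=\sum(1+e_j)4^j-\sum4^j$. We may therefore assume that the digits of $f$ are $a_j=1+e_j$, where the bit string $e$ is togglable.

\emph{Recurrences.} If $g$ is togglable and $p$ is stored, then the solution of
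\begin{equation}\label{e:rec}
c_0=0,\qquad c_{j+1}=g_j\oplus p_jc_j
\end{equation}
is togglable. To see this, put $s_j=g_0\oplus\dots\oplus g_{j-1}$ and $\gamma_j=c_j\oplus s_j$. Then $\gamma_{j+1}$ equals $\gamma_j$ if $p_j=1$, and $s_j$ otherwise. Hence $\gamma$ is the carry string of the addition $s+(s\oplus p)$, whose result is $p\oplus\gamma$. For stored $s$, Fact~\ref{f:add} lets us toggle $\gamma$. For fixed $p$ it is XOR-linear in $s$, so Lemma~\ref{l:rules}(a) proves the claim. Splitting each step in two extends the claim to the case where each $p_j$ is a product of two stored bits.

\emph{Labels.} Let cell $j$ consist of the digit $z_j$ and one borrowed bit $d_j$. Replace the digit by the label $\cV_1,\cI,\cV_0$ or $\cP$ according as $u_j=(z_j+a_j)\bmod4$ is $0,1,2$ or $3$. If the incoming carry is $c_j$, the outgoing carry is $v$ for $\cV_v$, $e_j$ for $\cI$, and $c_j$ for $\cP$. We use this rule to define the carries of any sequence of labels. The label $\cP$ is a product of two stored bits, so the carries are togglable by Eq.~\eqref{e:rec}. Now do the following in every cell.
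\begin{enumerate}
\item If $c_j=e_j$, exchange $\cI$ and $\cV_{e_j}$.
\item Exchange $\cP$ and $\cV_{c_j}$.
\item Decode $\cV_1\mapsto0$, $\cV_0\mapsto3$, $\cP\mapsto a_j$, $\cI\mapsto3-a_j$.
\end{enumerate}
The first two steps preserve all carries and produce these labels:
\[
\begin{array}{c|cccc}
(e_j,c_j)&u_j=0&u_j=1&u_j=2&u_j=3\\\hline
(0,0)&\cV_1&\cP&\cI&\cV_0\\
(0,1)&\cP&\cI&\cV_0&\cV_1\\
(1,0)&\cV_1&\cI&\cP&\cV_0\\
(1,1)&\cI&\cP&\cV_0&\cV_1
\end{array}
\]
Every entry decodes to $(u_j+c_j)\bmod4$, as required. The exchange in step 1 preserves the carries wherever it is applied. Hence Lemma~\ref{l:rules}(c) implements the labelling and steps 1 and 3.

\emph{Step 2.} Treat the cells with $d_j=\beta$, first for $\beta=0$ and then for $\beta=1$. Call a cell \emph{active} if its state has the form $(\cV_{v_j},\beta)$, and \emph{inert} if it is neither active nor labelled $\cP$. Let $\Theta$ replace $v_j$ by $v_j\oplus c_j$ in all active cells simultaneously. This map is triangular, hence invertible. Since the required exchange preserves the carries, conjugation by $\Theta$ turns it into the local exchange $(\cV_0,\beta)\leftrightarrow(\cP,\beta)$. It remains to implement $\Theta$.

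With everything except the active bits fixed, $\Theta$ is affine, say $\Theta(v)=Lv\oplus\Theta(0)$. Both $\Theta(s)$ and $\Theta^{-1}(s)$ have entries $s_j\oplus c_j$, where $c$ solves an instance of Eq.~\eqref{e:rec}. In both instances $g_j$ is $s_j$ on active cells, $0$ on $\cP$ cells, and the outgoing carry on inert cells. For $\Theta$, $p_j$ indicates the $\cP$ cells. For $\Theta^{-1}$, it indicates the non-inert cells. These make up four of the eight cell states, so this $p_j$ is a stored bit after a fixed re-encoding. Thus $\Theta(0)$ and $L^{\pm1}s$ are togglable whenever $s$ is.

Now borrow a string $s$. On the active positions perform
\[
s\xe Lv,\qquad v\xe L^{-1}s,\qquad s\xe Lv,\qquad v\leftrightarrow s,\qquad v\xe\Theta(0),
\]
using Lemma~\ref{l:rules}(c) for the two updates of $v$. This replaces $v$ by $\Theta(v)$ and disturbs only $s$. The whole construction has $O(1)$ stages, each of linear size and at most logarithmic depth.
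\end{proof}

We also need to recover an integer from its effect on a modular counter.

\begin{lemma}\label{l:wrap}
Suppose that an integer $0\le\Delta<2^{w-1}$ can be accumulated modulo $2^w$. Let $u$ be any stored $w$-bit word, and put $u'=(u+\Delta)\bmod2^w$. Let $o=1$ if the top bits of $u$ and $u'$ are $1$ and $0$, and $o=0$ otherwise. Then
\begin{equation}\label{e:wrap}
\Delta=u'-u+2^wo,
\end{equation}
and $u$, $u'$ and $o$ can be toggled with $O(1)$ calls.
\end{lemma}

\begin{proof}
An overflow forces $u>2^{w-1}>u'$. Conversely, $o=1$ implies $u'<u$, which is an overflow. To toggle $u'$, add $\Delta$ to $u$, XOR the word onto the target, and subtract $\Delta$. Lemma~\ref{l:rules} then gives $o$.
\end{proof}

\subsection{QFT-Based Multi-Input Adder}

As in Refs.~\cite{draper,kurt}, many additions can share one QFT and one inverse QFT. To run their controlled phases in parallel we pass the inputs through borrowed counters. Ref.~\cite{hamming} uses borrowed registers for the same purpose. This is the only place where non-classical gates occur.

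\begin{lemma}\label{l:multi}
Let $2\le w\le K$. Any $K$ linear forms modulo $2^w$ in $K$ stored bits can be accumulated in depth $O(\log K+\log^2w)$, with $K^{O(1)}$ gates and borrowed qubits. Classical gates suffice if $K^{O(1)}$ clean ancillas are available.
\end{lemma}

\begin{proof}
Expanding the coefficients in binary writes each form as $\sum_{j<w}2^jh_j$, where $h_j$ is the Hamming weight of a subset of the bits. Fan-out toggles separate copies of the inputs for all these weights, so they can be treated in parallel.

Consider one weight $h=\sum_iv_i$ and a target of $l=\lceil\log K\rceil+2$ bits. Apply the QFT to the target, in depth $O(l)$, and call its bits $\rho_a$. Borrow an $l$-bit word $Y_{ia}$ for each pair $(i,a)$, and define the diagonal operator
\begin{equation}
\Omega=\exp\Big(\frac{2\pi\mathrm{i}}{2^l}\sum_{i,a}2^a\rho_aY_{ia}\Big).
\end{equation}
Apply $\Omega^{-1}$, add $v_i$ to every $Y_{ia}$ by Lemma~\ref{l:virtual}, apply $\Omega$, and undo the additions. The net phase is $\exp(2\pi\mathrm{i}\rho h/2^l)$, where $\rho=\sum_a2^a\rho_a$. After the inverse QFT, the target has increased by $h$ modulo $2^l$.

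In $\Omega$, each bit $y$ of the borrowed words is coupled to just one $\rho_a$, and $2\rho_ay=\rho_a+y-(\rho_a\oplus y)$. The terms depending on $\rho_a$ alone cancel between $\Omega^{-1}$ and $\Omega$. The other terms take two layers of phase gates and two fan-outs from each $\rho_a$, so their depth is $O(\log K)$.

Since $h<2^{l-1}$, Lemmas~\ref{l:wrap} and \ref{l:virtual} now accumulate $h$ modulo $2^w$. A binary tree of shifted additions forms $\sum2^jh_j$ in depth $O(\log^2w)$, and Lemma~\ref{l:rules}(a) applies. With clean ancillas, the weights can instead be computed and uncomputed by carry-save trees.
\end{proof}

\subsection{Multiplication by Convolution}

For $n$-bit integers $x$ and $y$, put
\begin{equation}\label{e:par}
\ell=\lceil\log n\rceil,\qquad \nu=\lceil n/\ell\rceil,\qquad w=4\ell,\qquad R=\Z/2^w.
\end{equation}

\begin{lemma}\label{l:reduce}
Suppose that the product of two polynomials with $\nu$ coefficients in $R$ can be accumulated. Then $xy$ is a signed sum of nine togglable integers of $O(n)$ bits, which depend on $x$, $y$ and $O(n)$ arbitrary stored bits. Each toggle takes $O(1)$ calls, $O(n)$ further classical gates and qubits, and further depth $O(\log n)$.
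\end{lemma}

\begin{proof}
By Lemma~\ref{l:virtual}, the base-$2^\ell$ digits of $x$ and $y$ can be accumulated as elements of $R$. By Lemma~\ref{l:rules}(b), so can their convolution $(\Delta_j)$. We have $xy=\sum_j\Delta_j2^{j\ell}$ and $\Delta_j<\nu2^{2\ell}\le2^{w-1}$. Apply Eq.~\eqref{e:wrap} to each $\Delta_j$, with its own word $u_j$. Within one residue class of $j$ modulo 4, the terms $u_j2^{j\ell}$ occupy disjoint bit positions, and so do the terms $u_j'2^{j\ell}$. This gives eight integers. The ninth is $\sum_jo_j2^{j\ell+w}$.
\end{proof}

A \emph{shear} is an operation $u\pe av$ on two different registers, where $a$ is a constant of the ring. A \emph{program} is a sequence of layers of shears on disjoint registers. Invertible monomial matrices, that is, permutations combined with scalings by units, are allowed between layers at no cost. A shear conjugated by such a matrix is a shear, so all of them can be moved to the end and absorbed into the read-out. Over a local ring, Gaussian elimination gives every invertible matrix of bounded size a program of bounded size.

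We need a slower multiplier for the entries of our Fourier transform. It is Sch\"onhage's ternary algorithm \cite{schonhage}, in the accumulating form studied by Dumas and Grenet \cite{dumas}.

\begin{lemma}\label{l:ring}
Let $w\ge2$, $R=\Z/2^w$ and $G=R[\xi]/(\phi)$, where $\phi$ is monic of degree $r$. A product in $G$ can be accumulated by classical gates on $O(wr)$ qubits in depth $(\log 2wr)^{O(1)}$. One factor may be a constant.
\end{lemma}

\begin{proof}
Constants can be accumulated by Lemma~\ref{l:virtual}, so they need no separate treatment. We first show that polynomials with $\nu$ coefficients can be multiplied on $O(\nu)$ words in $(\log2\nu)^{O(1)}$ rounds of word additions and products.

Let $\mu$ be the least power of 3 with $\mu^2\ge\nu$, and cut each polynomial into at most $\mu$ pieces of length $\mu$. In $R[X]/(X^{2\mu}+X^\mu+1)$ the element $X$ is a principal root of unity of order $3\mu$. The product is therefore obtained from three Fourier transforms of length $3\mu$, from $3\mu$ products of length $2\mu$, and from $O(1)$ rounds of additions. Each transform has a program of depth $O(\log\nu)$, because a power of $X$ permutes the coefficient pairs $(i,i+\mu)$ and acts invertibly within each pair.

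Lemma~\ref{l:rules} composes these steps with at most $C_0\nu$ borrowed words. Run the recursive products at most $\nu/(4\mu)$ at a time, which gives $O(1)$ batches for large $\nu$. If each borrows at most $2C\mu$ words, the total is at most $(C_0+C/2)\nu$. This is at most $C\nu$ for $C\ge2C_0$. The number of rounds satisfies $D(\nu)=O(D(2\mu)+\log\nu)$ with $2\mu<6\sqrt\nu$, so it is polylogarithmic.

Next apply Lemmas~\ref{l:reduce} and \ref{l:virtual} to $w$-bit integers. The words that arise have $O(\log w)$ bits, and we multiply them by adding togglable partial products one at a time. This accumulates products in $R$ on $O(w)$ qubits in depth polylogarithmic in $w$. Finally, the polynomial quotient of a product $A$ by $\phi$ is $\lfloor A\lfloor\xi^{2r}/\phi\rfloor/\xi^{2r}\rfloor$. Reduction modulo $\phi$ thus takes two products with constant polynomials, and Lemma~\ref{l:rules} completes the proof.
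\end{proof}

\section{Results and Discussion}

\begin{theorem}\label{t:main}
There is a constant $\kappa>0$ such that, for all sufficiently large $n$, the map
\begin{equation}
\ket{x}\ket{y}\ket{z}\longmapsto\ket{x}\ket{y}\ket{z+xy\bmod2^{2n}},\qquad 0\le x,y<2^n,\quad 0\le z<2^{2n},
\end{equation}
has an exact circuit on $4n$ qubits with depth $O(\log n)$ and $O(n(\log n)^{1-\kappa})$ gates. The same depth and size are attained by classical gates alone with $O(n2^{-(\log n)^\kappa})$ clean ancillas.
\end{theorem}

Taking $z=0$ gives the non-modular product of Ref.~\cite{kurt}. The depth is optimal even with unlimited ancillas. Bit $n-1$ of $xy$ depends on bit $i$ of $x$, as the choice $y=2^{n-1-i}$ shows, and likewise on every bit of $y$. With gates on at most three qubits, its backward light cone contains these $2n$ bits only if the depth is at least $\log_3(2n)$.

An ordinary fast Fourier transform does not reach this bound, because it has about $\log n$ layers and each addition has non-constant depth. We first reduce the number of operations and then convert that saving into depth.

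From now on $G$ is the Galois ring $R[\xi]/(\phi)$, where $\phi$ is irreducible modulo 2 and has even degree $r\ge4$. This is a local ring with residue field $\F_{2^r}$. By Hensel lifting, it contains a principal root of unity of every order $N$ dividing $2^r-1$. We write $F_N$ for the corresponding Fourier matrix and $\omega$ for the cube root of unity. The inverse $F_N^{-1}$ equals $F_N$ times a monomial matrix.

\subsection{Fourier Transforms with Few Operations}

The ideas of this subsection come from Refs.~\cite{oaimult,oaidft}: a network with changes of frame, and the synchronization of small Fourier transforms that use no extra registers. The Fourier network given there divides by 2, which is impossible in $G$. We therefore prove a ternary version.

\begin{lemma}\label{l:power}
There is an absolute constant $0<\theta<1$ such that $F_3^{\otimes j}$ has a program on exactly $3^j$ registers, with $O(j^\theta)$ shears per register and depth polynomial in $j$.
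\end{lemma}

\begin{proof}
\emph{Frames.} Put $h=50$, and consider arrays over $G$ indexed by matrices $\eta\in\F_3^{h\times f}$. Let $\mathcal F=F_3^{\otimes hf}$. For a symmetric $h\times h$ matrix $Q$ over $\F_3$, define
\begin{equation}
\Phi(Q)=\mathcal F^{-1}\operatorname{diag}\big(\omega^{\operatorname{tr}\eta^TQ\eta}\big)\mathcal F .
\end{equation}
Then $\Phi(Q+Q')=\Phi(Q)\Phi(Q')$ and $\Phi(I)=C^{\otimes hf}$, where $C_{ab}=\frac13(1+2\omega)\omega^{-(a-b)^2}$. Since $(1+2\omega)^2=-3$ is a unit, $C^{\pm1}$ equals $F_3$ up to monomial factors on both sides.

A \emph{row step} applies $(C^{\pm1})^{\otimes f}$ along one row of the index of one array. Every symmetric $Q$ is congruent to a diagonal matrix with entries $0,\pm1$. Hence $\Phi(Q)$ takes $\operatorname{rank}Q$ row steps after a permutation of the indices.

An array \emph{in frame} $Q$ stores $\Phi(Q)$ applied to its logical value. Moving it to frame $Q'$ takes $\operatorname{rank}(Q'-Q)$ row steps. An entrywise shear between arrays in the same frame acts as that shear on their logical values.

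\emph{One stage.} For each 4-element set $T\subset\{1,\dots,h\}$, let $u_T\in\F_3^h$ be its indicator vector and put $P_T=u_Tu_T^T$. Then $u_T\cdot u_T=1$, and $u_S\perp u_T$ exactly when $|S\cap T|\in\{0,3\}$. Take arrays $x_T$ and $y_T$ for each $T$, an array $s_{ST}$ for each ordered orthogonal pair, and an array $c_A$ for each set $A$ with $|A|\le2$. Regard $x_T$ as starting in frame $P_T$ and all other arrays as starting in frame 0. For $\alpha=\pm1$, perform the following updates in order, first moving the arrays involved to the stated frame:
\[
\begin{array}{l|c}
\text{update}&\text{frame}\\\hline
y_S\me\frac\alpha3\big(\sum_{A\subset S}(-1)^{|A|}c_A-\sum_Ts_{ST}\big)&0\\
s_{ST}\pe x_T&P_T\\
c_A\pe\sum_{T\supset A}x_T&I\\
y_S\pe\frac\alpha3\sum_{A\subset S}(-1)^{|A|}c_A&0\\
y_S\me\frac\alpha3\sum_Ts_{ST}&I-P_S\\
s_{ST}\me x_T,\quad c_A\me\sum_{T\supset A}x_T&I
\end{array}
\]
For $i=|S\cap T|=0,\dots,4$, the number $1-i+\binom i2$ equals $1,0,0,1,3$. The arrays $s_{ST}$ cancel the two values 1. The logical effect is therefore $y_T\pe\alpha x_T$, with everything else restored.

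Each $x_T$ and $y_T$ takes $h-1$ row steps. Each $s_{ST}$ follows the path $0,P_T,I-P_S,I$ and takes $1+(h-2)+1=h$ steps, since $u_S$ and $u_T$ are orthonormal. Each $c_A$ takes $3h$ steps.

The stored arrays $s_{ST}$ and $c_A$ are multiplied by $\Phi(I)$. By Witt's theorem, an orthogonal matrix takes $u_T$ to the first basis vector. After the corresponding re-indexing, the stored pair $(x_T,y_T)$ undergoes
\begin{equation}\label{e:stage}
(x,y)\longmapsto\big(Ex,\;E(y+\alpha Z^{-1}x)\big).
\end{equation}
Here $Z$ applies $C^{\otimes f}$ along row 1, and $E$ applies it along each of the other $h-1$ rows. Negating all frames inverts both $E$ and $Z$.

\emph{Three stages.} Now let the indices have $3h$ rows, and run three stages. For $s_{ST}$ and $c_A$, use three disjoint sets of $h$ rows. For the pairs, use three sets that share only row 1. In the second stage, negate the frames and exchange the roles of $x$ and $y$. Apart from the commuting factors $E^{\pm1}$, each pair undergoes
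\[
y\pe Z^{-1}x,\qquad x\me Zy,\qquad y\pe Z^{-1}x,
\]
which sends $(x,y)$ to $(-Zy,Z^{-1}x)$. Thus $3h-2$ rows of both arrays have been transformed with $3h-3$ steps each. Transform the last two rows directly. Finally, add directly transformed arrays until the total number $W$ of arrays is a power of 3. Up to monomial matrices, every array has received $F_3^{\otimes3hf}$. The number of row steps is
\begin{equation}
\Lambda=3hW-2\binom h4+6h\Big(1+h+\binom h2\Big)=3hW-77800 .
\end{equation}

\emph{Recursion.} To apply $F_3^{\otimes j}$, use $\log_3W$ index digits to number the arrays, and take $f=\lfloor(j-\log_3W)/3h\rfloor$. Transform those digits and the $O(1)$ leftover digits directly, and perform the row steps recursively. Bounded $j$ is handled directly. The number of shears per register and the depth satisfy
\[
t(j)\le(\Lambda/W)\,t(f)+O(1),\qquad D(j)\le\Lambda D(f)+O(1).
\]
Since $1<\Lambda/W<3h$, the lemma holds with $\theta=\log_{3h}(\Lambda/W)$.
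\end{proof}

\begin{lemma}\label{l:block}
There is an absolute constant $c$ with the following property. Let $p_1,\dots,p_d\le P$ be primes dividing $2^r-1$, and suppose that some power of 3 that is at least $2P$ also divides $2^r-1$. Then
\begin{equation}\label{e:A}
A=\bigotimes_{i=1}^d(F_{p_i}\otimes I_c)
\end{equation}
has a program without extra registers, with $O(d^\theta\log P)$ shears per register and depth $O(d^{O(1)}\log P)$.
\end{lemma}

\begin{proof}
Bluestein's identity $2ab=a^2+b^2-(a-b)^2$ \cite{bluestein} reduces $F_p$ to a cyclic convolution whose length is a power of 3 between $2p$ and $6p$. Radix-3 transforms and the identity of Lemma~\ref{l:rules}(a) give programs for $y\pe\pm F_p^{\pm1}x$. They have depth $O(\log p)$ and borrow $O(p)$ registers. Three of them send $(x,y)$ to $(-F_p^{-1}y,F_px)$, which is $F_p\oplus F_p$ up to a monomial matrix. Let $c$ be a large even constant, and treat the $c$ vectors in pairs, borrowing the others. Thus $F_p\otimes I_c$ has a program of depth $O(\log p)$ without extra registers.

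Next we express a shear by a bounded word in $F_3$ and monomial matrices on three registers. Let $X$ be the cyclic shift, and let $a$ and $1+a^3$ be units. The matrix $I+aX$ is invertible and is diagonalized by $F_3$. A diagonal conjugation turns it into
\[
B_\beta=\begin{pmatrix}1&\beta&0\\0&1&1\\1&0&1\end{pmatrix},\qquad\beta=a^3 .
\]
The residue field has at least five nonzero cubes, so we can choose two such values with $\beta'-\beta$ a unit. Then $B_{\beta'}B_\beta^{-1}$ differs from $I$ only in its first row. That row is $(1+\beta',\,\beta'-\beta,\,\beta-\beta')/(1+\beta)$, and all its entries are units. Diagonal scalings now give $v_1\pe a_2v_2+a_3v_3$ for arbitrary units $a_2,a_3$. Every element of $G$ is a sum of two units, so two such operations with opposite $a_3$ give any shear.

Split each layer of the program for $F_{p_i}\otimes I_c$ into two, so that every shear has its own third register. The matrix becomes a product of $O(\log P)$ factors, which alternate between monomial matrices and direct sums of copies of $F_3$ and $1$. Pad these products to a common length and take their tensor product factor by factor. Each resulting factor is monomial or a direct sum of powers $F_3^{\otimes j}$ with $j\le d$. Apply Lemma~\ref{l:power}.
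\end{proof}

\subsection{Fourier Transforms in Logarithmic Depth}

In the program of Lemma~\ref{l:block}, a typical register is idle most of the time. We run many such programs simultaneously along different tensor factors. Almost every register then has nearly the average amount of work, and we postpone the work of those that have much more.

\begin{lemma}\label{l:depth}
There is an absolute constant $\kappa>0$ with the following property. Put $m=\log n$. Suppose that the matrix $A$ in Eq.~\eqref{e:A} has size $M\le n$, and that $\log(wrP)=(\log m)^{O(1)}$. Then $A$ can be accumulated on $O(Mwr)$ qubits in depth $O(m)$, with $O(Mwr\,m^{1-\kappa})$ gates. Classical gates suffice with $O(M2^{-m^\kappa})$ clean ancillas.
\end{lemma}

\begin{proof}
\emph{Blocks.} Let $b=\lceil m^\gamma\rceil$ for a constant $\gamma>0$ chosen below. Group the tensor factors into blocks, so that $A=A_1\otimes\dots\otimes A_k$. Every block has size at most $2^{2b}$, and all but the last have size at least $2^b$. Hence $k=O(m/b)$. By Lemma~\ref{l:block}, for large $n$ each block has a program with
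\[
\text{at most }\sigma=b^\theta(\log m)^{O(1)}\text{ shears per register and depth }D\le b^{C_1},
\]
where $C_1$ is absolute. Set $\gamma=1/(4C_1+8)$ and $\lambda=b^2$, so that $D\lambda=O(m^{1/4})$. Fix $0<\kappa<\gamma(1-\theta)$.

Move all monomial matrices to the end, where they cost one round of ring products. We may then write $A=L_D\cdots L_1$, where $L_t$ is the tensor product of the $t$-th layers of the $k$ programs.

\emph{Exceptional indices.} For an index $i=(i_1,\dots,i_k)$, call block $j$ \emph{busy} at time $t$ if register $i_j$ takes part in a shear in the $t$-th layer of its program. The matrix $L_t$ is a direct sum of components, and all indices of a component have the same busy blocks. A component with $a$ busy blocks is a tensor product of $a$ shears, so it takes $a$ layers.

For a uniformly random index, the blocks are busy independently at a given time. Their probabilities $\pi_{tj}$ satisfy $\sum_t\pi_{tj}\le2\sigma$. Put $q=\lceil\sqrt k\rceil$, and divide the blocks into at most $q$ groups of at most $q$ blocks. For a group $J$, let $X_{tJ}$ count its busy blocks and put $\mu_{tJ}=\sum_{j\in J}\pi_{tj}$. Call $J$ \emph{overloaded} if $X_{tJ}>2\mu_{tJ}+\lambda$. This depends only on the coordinates of $i$ in $J$, and Markov's inequality gives
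\begin{equation}\label{e:tail}
\Pr[J\text{ overloaded at time }t]\le2^{-2\mu_{tJ}-\lambda}\prod_{j\in J}(1+\pi_{tj})\le2^{-\lambda}.
\end{equation}
Call an index \emph{exceptional} at time $t$ if at least two groups are overloaded. The probabilities serve only to count indices; the circuit is deterministic.

Let $S_t$ agree with $L_t$ on the non-exceptional components and be the identity on the others. It has a program of depth at most $2\sum_j\pi_{tj}+q\lambda+q$, where the last term pays for one overloaded group. The total depth of $S_1,\dots,S_D$ is therefore at most
\begin{equation}\label{e:bulk}
4\sigma k+Dq(\lambda+1)\le m^{1-\gamma(1-\theta)}(\log m)^{O(1)}+O(m^{3/4}).
\end{equation}

\emph{Exact decomposition.} Let $\Pi_t$ restrict an array to the indices that are exceptional at time $t$. Then
\[
L_t-S_t=\Pi_t^T\Pi_t(L_t-I)=(L_t-I)\Pi_t^T\Pi_t .
\]
Expand the product of the factors $S_t+(L_t-S_t)$. Collect its terms by the first time $s$ and the last time $t$ at which the second summand is chosen. This gives
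\begin{equation}\label{e:split}
A=S_D\cdots S_1+\sum_{s\le t}\big(S_D\cdots S_{t+1}\Pi_t^T\big)\,K_{ts}\,\big(\Pi_sS_{s-1}\cdots S_1\big),
\end{equation}
where $K_{tt}=\Pi_t(L_t-I)\Pi_t^T$ and, for $s<t$,
\[
K_{ts}=\Pi_t(L_t-I)L_{t-1}\cdots L_{s+1}(L_s-I)\Pi_s^T .
\]
Write Eq.~\eqref{e:split} in block form as $A=S+UKV$.

To compute $V$, run $S_1,\dots,S_D$ and copy out the exceptional entries before each step. To compute $U$, run them on a zero array and add in the $t$-th input after step $t$. By Eq.~\eqref{e:tail}, this needs at most $Dq2^{-\lambda}M\le M$ further registers. By Lemma~\ref{l:ring}, one layer of shears has circuit depth $(\log m)^{O(1)}$. Equation~\eqref{e:bulk} and Lemma~\ref{l:rules}(a) thus accumulate $S$, $U$ and $V$ on $O(Mwr)$ qubits in depth $O(m^{1-\kappa})$. Their gate count is at most the product of these two bounds.

\emph{The correction.} Each $K_{ts}$ is a signed sum of at most four matrices $\Pi_tB\Pi_s^T$. Here $B$ is a product of consecutive layers, so it has the form $B_1\otimes\dots\otimes B_k$. Partition the rows of such a matrix by their first overloaded group $J$ at time $t$. For each $J$, partition the columns by their first overloaded group $J'\ne J$ at time $s$. Such a group exists because every exceptional index has two. This gives $O(D^2q^2)$ pieces in all. Evaluate a piece as follows.
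\begin{enumerate}
\item Pad its input with zeros to an array on all indices for which $J'$ is overloaded at time $s$.
\item Apply the factors $B_j$ with $j\notin J'$, one at a time.
\item Keep only the entries for which $J$ is overloaded at time $t$, and pad with zeros along the coordinates in $J'$.
\item Apply the factors $B_j$ with $j\in J'$, and read off the required rows.
\end{enumerate}
At every moment the coordinates of one group are confined to an overloaded set. By Eq.~\eqref{e:tail}, every array therefore has at most $2^{-\lambda}M$ entries.

Accumulate each application of a factor $B_j$ into a new array. Along one line of the array, this consists of $2^{O(b)}$ linear forms modulo $2^w$ in $2^{O(b)}$ stored bits. By Lemma~\ref{l:multi}, it takes depth $O(b)$ and $2^{O(b)}$ gates and qubits. All lines and all pieces run in parallel. Trees of $O(\log m)$ rounds of additions distribute the inputs and sum the outputs. The depth is $O(kb+\log m\log w)=O(m)$. For large $n$, the number of gates and qubits is
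\begin{equation}\label{e:small}
m^{O(1)}2^{O(b)-\lambda}M\le2^{-b^2/2}M .
\end{equation}

This circuit performs an additive bijection on its arrays. Lemma~\ref{l:rules}(a), applied once to the whole circuit, therefore replaces the zero arrays by borrowed ones at a constant-factor cost. The same lemma composes $U$, $K$ and $V$. Lemma~\ref{l:multi} was used only for $K$, so Eq.~\eqref{e:small} also bounds the clean ancillas of the classical version.
\end{proof}

\subsection{The Multiplier}

It remains to choose a ring with enough roots of unity and to find qubits to borrow. For the first task we follow Harvey, van der Hoeven and Lecerf \cite{hhl} in using the next result.

\begin{fact}[Ref.~\cite{apr}, Theorem 3]\label{f:apr}
For every large $X$ there is a positive integer $r_0\le(\log X)^{O(\log\log\log X)}$ such that the product of the primes $p$ with $(p-1)\mid r_0$ exceeds $\sqrt X$.
\end{fact}

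\begin{proof}[Proof of Theorem~\ref{t:main}]
\emph{The ring.} Take the parameters of Eq.~\eqref{e:par}, put $m=\log n$, and apply Fact~\ref{f:apr} with $X=4n^2$. The odd primes that it supplies are at most $P=r_0+1$, divide $2^{r_0}-1$, and have product greater than $n$. Let $3^e$ be the least power of 3 that is at least $2P$, and put $r_1=2\cdot3^er_0$. Multiplying these primes one at a time, we obtain a squarefree $N$ with
\[
\nu/(r_1P)<N\le\nu/r_1 .
\]
Let $r$ be the least multiple of $r_1$ with $rN\ge8\nu$. Then $rN\le9\nu$ and $r\le9r_1P$, and both $N$ and $3^e$ divide $2^r-1$. In particular,
\[
Nwr=O(n),\qquad N=n^{1-o(1)},\qquad\log(wrP)=(\log m)^{O(1)}.
\]

\emph{The transform.} Up to permutations, $F_N$ is the tensor product of the matrices $F_p$ for $p\mid N$ \cite{good}. The number $d$ of these primes satisfies $d!\le N$, so $c^d=N^{o(1)}$. Split the primes so that $N=N_1N_2$, with both factors equal to $N^{1/2+o(1)}$. To apply $F_{N_1}\otimes I_{N_2}$, pad the second dimension to a multiple of $c^d$. This at most doubles it. The padded matrix is a direct sum of copies of a matrix of the form \eqref{e:A}, to which we apply Lemma~\ref{l:depth} in parallel. Treat $I_{N_1}\otimes F_{N_2}$ in the same way. By Lemma~\ref{l:rules}(a), $F_N^{\pm1}$ can be accumulated on $O(n)$ qubits in depth $O(m)$, with $O(nm^{1-\kappa})$ gates.

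\emph{The product.} Given two polynomials with $\nu$ coefficients in $R$, pack each run of $r/2$ coefficients into one element of $G$. Products of packed elements have degree below $r$, so they are not reduced modulo $\phi$. There are at most $N/4+1$ packed elements in each polynomial, so their cyclic convolution of length $N$ does not wrap around. This convolution takes three transforms and one round of products in $G$. One round of additions unpacks it. By Lemmas~\ref{l:rules}, \ref{l:reduce} and \ref{l:ring}, $xy$ is a signed sum of nine integers, each togglable within the bounds just obtained for $F_N$.

\emph{Removing the workspace.} Let $Q$ be a large constant, and cut $x$ and $y$ into $Q$ pieces of at most $n'=\lceil n/Q\rceil$ bits. Treat the $Q^2$ pairs of pieces in turn. Let $f$ be one of the nine integers belonging to a pair, shifted to its position and truncated to $2n$ bits. We show how to add $f$ to $z$; the inverse circuit subtracts it.

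Cut $z$ and $f$ into at most $2Q$ segments $z_i$ and $f_i$ of at most $n'$ bits. Let $c_i$ be the carry into segment $i$ of $z+f$, so that $c_0=0$. Suppose that $c_i$ can be toggled. To toggle $c_{i+1}$ onto a bit $t$, attach $t$ to $z_i$ as its top bit. Add $f_i$ and $c_i$ to this extended word by Lemma~\ref{l:virtual}, and then subtract them from $z_i$ alone. Hence all carries can be toggled. Now add $f_i$ and $c_i$ to $z_i$, starting with the most significant segment, so that each carry depends only on segments not yet changed. The number of calls depends only on $Q$.

Reserve $O(n')$ qubits for the words $u_j$ of Lemma~\ref{l:reduce}. All other workspace is borrowed, and the nested calls for the carries have one-bit targets. They can therefore share a single pool of $O(n')$ qubits. Both implied constants are independent of $Q$. For large $Q$, the other pieces of $x$ and $y$ contain enough qubits for both purposes, since they have at least $2n-2n'$ bits. The signed sum of the nine integers does not depend on the values of these qubits, and they are all restored. The depth and size bounds have changed only by a constant factor. The classical version follows from the last assertion of Lemma~\ref{l:depth}.
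\end{proof}

\subsection{Three-Bit Example}

The full construction needs large $n$, but the cancellation of borrowed values in Lemma~\ref{l:reduce} can be followed by hand. Take $x=7$ and $y=5$, so that $\ell=2$ and $w=8$. The base-4 digits, least significant first, are $(3,1)$ and $(1,1)$. Their convolution is $\Delta=(3,4,1)$. Suppose that the borrowed words happen to hold $u=(200,254,255)$. Then $u'=(203,2,0)$ and $o=(0,1,1)$, and the target increases by
\begin{equation}
\sum_ju'_j4^j-\sum_ju_j4^j+256\sum_jo_j4^j=211-5296+5120=35 .
\end{equation}
Each of the three sums depends on the borrowed words, but their combination is always $xy$.

\section{Conclusion}

Two $n$-bit integers can be multiplied exactly in depth $\Theta(\log n)$ on the $4n$ input and output qubits, with $o(n\log n)$ gates. Ancillas can therefore reduce the depth of a unitary multiplier by at most a constant factor.

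The result is asymptotic. The constants are enormous and $\kappa$ is very small, so the circuit is not a practical proposal. It assumes all-to-all connectivity, and its ancilla-free version assumes exact QFT phase gates. The gate count is not claimed to be optimal: without constraints on depth and workspace, Boolean circuits of size $O(n(\log n)^{1/2+\delta})$ are known for every $\delta>0$ (see Ref.~\cite{tomar}, which credits Zhou). Natural next steps are to reach that size at optimal depth and width, and to remove the last clean ancillas from the version with classical gates.

\end{document}
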